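\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[width=16.4cm,height=24.5cm]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[2]{\smallskip\noindent{\bf Step #1.} {\it #2}}

\begin{document}

\begin{center}
{\Large\bf The sharp blow-up profile of the semilinear heat equation\\[2pt]
near an arbitrary blow-up set}
\end{center}
\begin{center}
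Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine the profile of every nonnegative blow-up solution of
$$u_t-\Delta u=f(u),\qquad f(u)=u^pL(u),$$
where $p>1$ is Sobolev subcritical and $L$ is smoothly and slowly varying. No symmetry or nondegeneracy is assumed, and blow-up points need not be isolated. We construct a $C^\infty$ function $\psi\ge0$, vanishing exactly on the blow-up set, such that near this set
$$u(x,t)=(1+o(1))\,G^{-1}\Bigl(T-t+\inf_y\Bigl\{\psi(y)+\frac{p-1}{4p}\frac{|x-y|^2}{|\log\psi(x)|}\Bigr\}\Bigr),\qquad G(u)=\int_u^\infty\frac{dz}{f(z)}.$$
The zeros of $\psi$ have finite order, except for spatially homogeneous solutions. Taylor's formula then gives explicit profiles along blow-up manifolds of any order and codimension, and at degenerate isolated points of finite type. The formula is new even for $f(u)=u^p$. A local version covers exponential and faster nonlinearities.

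\medskip
\noindent{\bf Key words:} semilinear heat equation, blow-up profile, blow-up set, Hamilton--Jacobi equation.

\noindent{\bf AMS subject classifications:} 35K58, 35B44, 35B40, 35F21.
\end{abstract}

\section{Introduction}

Let $\Omega$ be $\R^n$ or a smooth bounded domain, let $0\le u_0\in L^\infty(\Omega)$, and let $u$ be the maximal classical solution of
\begin{equation}\label{eq}
\begin{cases}
u_t-\Delta u=f(u),&x\in\Omega,\ 0<t<T,\\
u=0,&x\in\partial\Omega,\ 0<t<T,\\
u(x,0)=u_0(x),&x\in\Omega.
\end{cases}
\end{equation}
We suppose that $T<\infty$. The blow-up set $\Sigma$ consists of the points $a\in\overline\Omega$ such that $u$ is unbounded in every neighborhood of $(a,T)$. The profile problem asks for an asymptotic equivalent of $u(x,t)$ in a full neighborhood of such a point.

For $f(u)=u^p$ with $1<p<p_S:=(n+2)/(n-2)_+$, the classification in \cite{GK,FK,FL,HV,V92,V93} attaches to each blow-up point a nonnegative homogeneous polynomial of even degree. If this polynomial is positive definite, the point is isolated and the final profile is known. Otherwise, the classification neither decides whether the point is isolated nor gives the size of $u$ along the null directions. In that case, profiles have been found along blow-up manifolds with quadratic behavior \cite{Z02,Z06} and for specially constructed solutions \cite{MZd}.

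Less is known without scale invariance. For $f(u)=u^pL(u)$ and radially decreasing solutions, Chabi and Souplet \cite{CS} proved that
\begin{equation}\label{CS}
u(x,t)=(1+o(1))\,G^{-1}\Bigl(T-t+\frac{p-1}{8p}\frac{|x|^2}{|\log|x||}\Bigr),\qquad G(u)=\int_u^\infty\frac{dz}{f(z)},
\end{equation}
as $(x,t)\to(0,T)$. The factor $L$ enters only through $G$, a property which they call structural universality. We show here that a formula of this kind holds for every solution, at every blow-up point.

\section{Main results}

\subsection{Statements of main results}

We assume that
\begin{equation}\label{f0}
f\in C^1([0,\infty)),\qquad f(0)\ge0,\qquad f\text{ is positive and $C^\infty$ near }\infty,
\end{equation}
and that, as $u\to\infty$,
\begin{equation}\label{f1}
f(u)=u^pL(u),\qquad uL'(u)=o(L(u)),\qquad u^kL^{(k)}(u)=O(L(u))\quad\text{for all }k\ge2.
\end{equation}
Put $q=p/(p-1)$. To a function $\psi\ge0$ on an open set $U$ we associate
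\begin{equation}\label{Phi}
\Phi(x)=\inf_{y\in U}\Bigl\{\psi(y)+\frac{|x-y|^2}{4q\,|\log\psi(x)|}\Bigr\}\quad\text{if }0<\psi(x)<1,\qquad \Phi(x)=0\quad\text{if }\psi(x)=0.
\end{equation}
We call $u$ \emph{homogeneous} if $\Omega=\R^n$ and $u(x,t)=G^{-1}(T-t)$ for $t$ near $T$.

\begin{thm}\label{main}
Let $1<p<p_S$, assume \eqref{f0}--\eqref{f1}, and let $u$ solve \eqref{eq} with $T<\infty$. Then $\Sigma\subset\Omega$. For every nonempty compact $K\subset\Sigma$ there are an open set $U\supset K$ and a nonnegative $\psi\in C^\infty(U)$ such that $\Sigma\cap U=\{\psi=0\}$ and
\begin{equation}\label{profile}
u(x,t)=(1+o(1))\,G^{-1}\bigl(T-t+\Phi(x)\bigr)\qquad\text{as }\dist(x,K)\to0,\ t\to T.
\end{equation}
Unless $u$ is homogeneous, $\psi$ vanishes to finite order at every point of $K$.
\end{thm}

If $\Omega$ is bounded one can take $K=\Sigma$, so that a single function describes the whole singularity.

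To make \eqref{profile} explicit, let $u$ be nonhomogeneous, place a blow-up point at the origin and take $K=\{0\}$. Let $m$ be the vanishing order of $\psi$ at $0$, which is even. Let $P\ge0$ be the term of degree $m$ in its Taylor series, and let $\ell$ be the rank of $\nabla^2\psi(0)$. The symbol $\sim$ denotes equality up to a factor $1+o(1)$.

\begin{coro}\label{cor}
In this situation the following hold near $0$.
\begin{itemize}
\item[(i)] {\bf (blow-up set)} $\Sigma$ has finite $\mathcal H^{n-1}$ measure and lies in a $C^\infty$ submanifold of codimension $\ell$.

\item[(ii)] {\bf (blow-up manifolds)} Suppose that, in orthonormal coordinates $x=(x',x'')\in\R^k\times\R^{n-k}$, $P$ depends only on $x'$ and is positive for $x'\ne0$. Suppose that the zeros of $\psi$ of order $m$ contain a topological manifold of dimension $n-k$ through $0$. Then $\Sigma$ is a $C^\infty$ graph $\{x'=h(x'')\}$ and, with $d=\dist(x,\Sigma)$,
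$$\Phi(x)\sim\frac{p-1}{8p}\frac{d^2}{|\log d|}\quad\text{if }m=2,\qquad \Phi(x)\sim P\bigl(x'-h(x'')\bigr)\quad\text{if }m\ge4.$$

\item[(iii)] {\bf (points of finite type)} Suppose that $u(x,T)\le|x|^{-N}$ for some $N$ and all small $x\neq0$. Then, in suitable orthonormal coordinates $x=(x',x'')\in\R^\ell\times\R^{n-\ell}$, there are polynomials $h=O(|x''|^2)$ and $g=O(|x''|^4)$, with $g>0$ for small $x''\ne0$, such that
\begin{equation}\label{ft}
\Phi(x)\sim g(x'')+\frac{p-1}{4p}\,\frac{|x'-h(x'')|^2}{\bigl|\log\bigl(g(x'')+|x'-h(x'')|^2\bigr)\bigr|}.
\end{equation}
In particular, if $m\ge4$ then $u(x,t)\sim G^{-1}(T-t+g(x))$ for a polynomial $g$.
\end{itemize}
\end{coro}

\subsection{Discussion and examples}

\begin{remark}
{\bf Meaning of the formula.} The content of Theorem~\ref{main} is that $\psi$ is smooth, although $G(u(\cdot,T))$ in general is not. All logarithmic corrections to the leading order profile come from the single operation \eqref{Phi}, which depends on $f$ only through $q$. The error in \eqref{profile} is relative. The formula therefore stays sharp arbitrarily close to $\Sigma$, also where $\Sigma$ is not a manifold or the order $m$ jumps.
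\end{remark}

\begin{example}
Condition \eqref{f1} holds for powers and iterates of the logarithm, for $\exp(\log^\nu u)$ with $0<\nu<1$, and for the oscillating factors listed in \cite{CS}. Compared with \cite{CS}, we need more derivatives of $L$ but no decay rate for $uL'/L$. Formula \eqref{CS} corresponds to $m=2$, $k=n$ in Corollary~\ref{cor}(ii).
\end{example}

\begin{remark}
{\bf Case of power nonlinearity.} For $f(u)=u^p$, the case $k=n$ of (ii) is due to Herrero and Vel\'azquez \cite{HV,V92}, and the measure bound in (i) to Vel\'azquez \cite{Vm}. For $m=2$ and $k<n$, the profile in (ii) goes back to Zaag \cite{Z02}, and $C^2$ regularity of $\Sigma$ was proved in \cite{Z06,GNZ}.

Merle and Zaag \cite{MZd} constructed solutions whose final profile is a negative power of a polynomial such as $x_1^2x_2^2+\delta(x_1^6+x_2^6)$. By (iii), every point of finite type with $m\ge4$ has a polynomial profile. In \cite{MZr} they studied sequences of blow-up points converging to a degenerate point in the plane, and found possible regimes $|x_1|\sim c|x_2|^\beta|\log|x_2||^\alpha$ with $\beta>0$. Theorem~\ref{main} forces $\alpha=0$, since otherwise a single Taylor monomial of $\psi$ would dominate along the sequence.
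\end{remark}

\begin{remark}
{\bf Related results and open points.} Radial analogues of \eqref{CS} for rapidly growing $f$ are in \cite{Cexp,Cfast}. Without symmetry, convergence to the ODE solution in backward parabolas is proved in \cite{Ch,FII}. For the absence of boundary blow-up in the power case, see \cite{HTZ} and its references. We do not determine which functions $\psi$ occur, nor whether every isolated blow-up point has finite type.
\end{remark}

\subsection{Ideas of proofs}

We work with $v=G(u)$, as in \cite{FI,FII}, and introduce similarity variables around \emph{every} point $a$ near $K$, whether or not $u$ blows up there. The linearization at the ODE solution has $n+1$ unstable directions, the affine functions. We truncate the nonlinearity so that $v$ still solves the equation and the Lipschitz constant tends to $0$ as $s=-\log(T-t)\to\infty$. For each $a$, one affine correction of the data then suppresses the unstable growth, and this correction is $C^\infty$ in $a$. The center manifold viewpoint comes from \cite{FK}, the use of a scale of weighted spaces from \cite{VG}, and the comparison of nearby centers from \cite{Z02,MZr}.

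The new step is to measure the difference between the true and the corrected solution by its most unstable component $\Psi(a,s)$. By translation invariance, the other $n$ unstable components are given by $\nabla_a\Psi$. Up to controlled errors, $\Psi$ then solves
$$\Psi_s+q|\nabla_a\Psi|^2=0$$
until it becomes comparable with $e^{-s}$, at which time it approximates $v(a,T)$. Formula \eqref{Phi} is the Hopf--Lax formula for this equation. Hamilton--Jacobi equations were used in \cite{GV} for weakly superlinear blow-up, as limits of the equation for the solution itself.

Section~3 states a local version of the theorem. Section~4 proves uniform ODE behavior. Section~5 derives the profile from the properties of $\Psi$, which is constructed in Section~6. Section~7 treats the vanishing order and completes the proofs. The Appendix collects the results that we quote.

\section{A local result for more general nonlinearities}

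Assume \eqref{f0} and that $G$ is finite near $\infty$. For small $v>0$ put $Q(v)=vf'(G^{-1}(v))$, and suppose that
\begin{equation}\label{f2}
Q(v)\to q\in[1,\infty),\qquad (v\partial_v)^kQ(v)=O(1)\quad\text{for all }k\ge1,\qquad\text{as }v\to0.
\end{equation}
This follows from \eqref{f1} for every $p>1$. It also holds, with $q=1$, for $e^u$, for $u^\beta e^{u^\alpha}$ with $\alpha>0$, and for $\exp(e^u)$; see the Appendix.

Let $u\ge0$ be a classical solution of $u_t-\Delta u=f(u)$ in $\Omega\times(0,T)$, where $\Omega$ is now any open set and no boundary condition is imposed. We call $a\in\Omega$ an \emph{ODE-type point} if, for some $c_0\in(0,1)$,
\begin{equation}\label{typeI}
u(x,t)\le G^{-1}\bigl(c_0(T-t)\bigr)\quad\text{near }(a,T),
\end{equation}
and
\begin{equation}\label{odelim}
\frac{G\bigl(u(a+y\sqrt{T-t},t)\bigr)}{T-t}\to1\quad\text{as }t\to T,\text{ locally uniformly in }y.
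\end{equation}

\begin{thm}\label{local}
Assume \eqref{f0} and \eqref{f2}, and let $K$ be a nonempty compact set of ODE-type points. There are an open set $U\supset K$ and a nonnegative $\psi\in C^\infty(U)$, with $\Sigma\cap U=\{\psi=0\}$, such that:
\begin{itemize}
\item[(i)] $G(u(x,t))\sim T-t+\Phi(x)$ as $\dist(x,K)\to0$ and $t\to T$, with $\Phi$ given by \eqref{Phi};
\item[(ii)] if $\psi$ vanishes to infinite order at $a\in K$, then $a$ is an interior point of $\Sigma$.
\end{itemize}
\end{thm}

There is no restriction on the dimension. Conditions under which every interior blow-up point of a type~I solution is of ODE type are given in \cite[Theorem~1.1]{FII}. They include $e^u$ and double exponentials when $n\le2$.

\section{Uniform ODE behavior}

Write $\tau=T-t$. Where $u$ is large, $v=G(u)$ is defined and satisfies
\begin{equation}\label{veq}
v_t=\Delta v-1-Q(v)\frac{|\nabla v|^2}{v}.
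\end{equation}
The quantity
$$\cE(v)=|v_t+1|+\frac{|\nabla v|^2}{v}+|\nabla^2v|+\sqrt v\,|\nabla v_t|$$
is invariant under the rescaling $v\mapsto\rho^{-1}v(x_0+\sqrt\rho\,x,t_0+\rho t)$. The next proposition is a local analogue of the ODE estimates of Merle and Zaag \cite{MZ98}.

\begin{prop}\label{ode}
Under the assumptions of Theorem~\ref{local}, there are an open set $U_0\supset K$, a time $t_0<T$ and a nondecreasing function $\omega\le\frac12$ with $\omega(0^+)=0$ such that, in $U_0\times[t_0,T)$, $v$ is defined and bounded and
\begin{equation}\label{flat}
\cE(v)\le\omega(v),\qquad|\nabla^j\partial_t^lv|\le C_{j,l}\,v^{1-j/2-l}\quad(j,l\ge0).
\end{equation}
\end{prop}

\subsection{Preliminaries}

Put $F=f\circ G^{-1}=-(G^{-1})'$. Then $vF'/F=-Q$. Hence $F(\rho\theta)/F(\rho)\to\theta^{-q}$ locally uniformly as $\rho\to0$, and $v^{3/4}F(v)$ decreases near $0$. We shall use the following interior estimate.
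\begin{itemize}
\item[(R)] If $\rho$ is small and a rescaling of $v$ by $\rho$ lies between two positive constants in a backward cylinder, then all its derivatives are bounded in smaller cylinders with the same top time, independently of $\rho$.
\end{itemize}
Indeed, $(u-G^{-1}(\rho))/(\rho F(\rho))$ is then bounded and solves, in the rescaled variables, a semilinear heat equation. By \eqref{f2}, its nonlinearity and the change of unknown to $v/\rho$ are bounded in every $C^k$. Estimate (R) also applies to \eqref{veq} with $Q\equiv q$.

\begin{lem}\label{liou}
Let $V>0$ solve $V_t=\Delta V-1-q|\nabla V|^2/V$ in $\R^n\times(-\infty,0)$, with $\cE(V)\le\frac12$. Then $V+t$ is constant.
\end{lem}

\begin{proof}
We adapt White's convexity argument for mean curvature flow \cite{W}. Fix a unit vector $e$ and suppose that $\theta:=\sup V_{ee}/(-V_t)$ is positive; note that $\theta\le1$. Rescale around points approaching the supremum, so that they become $(0,0)$ and $V$ takes the value $1$ there. For $t\le0$, the rescaled functions lie between $|t|/2$ and $C(1+|x|^2+|t|)$, and they exceed $\frac14$ when $|x|\le1$. By (R) we obtain a limit solution, still denoted $V$, for which $z=V_{ee}+\theta V_t$ satisfies $z\le0$ and $z(0,0)=0$. Differentiating the equation gives
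$$z_t-\Delta z+2q\frac{\nabla V}{V}\cdot\nabla z-q\frac{|\nabla V|^2}{V^2}z=-2qV\,|\nabla(V_e/V)|^2.$$
By the strong maximum principle, $z=0$ and $\nabla(V_e/V)=0$ for $t<0$. Since $V$ grows at most quadratically, $V_e=0$. Then $z=\theta V_t<0$, a contradiction. Thus the original $V$ is concave in $x$. Being positive, it is independent of $x$.
\end{proof}

The next lemma is a nondegeneracy criterion in the spirit of \cite{GK}.

\begin{lem}\label{bar}
Given $c_0\in(0,1)$ and $b>0$, there are $R,\kappa>0$ with the following property for small $\rho$. If
$$u\le G^{-1}(c_0\tau)\ \text{ for }0<\tau\le\rho,\qquad u(\cdot,T-\rho)\le G^{-1}((1+2b)\rho)$$
in $B_{R\sqrt\rho}(x_0)$, then $u\le G^{-1}(\kappa\rho)$ in $B_{\sqrt\rho}(x_0)\times[T-\rho,T)$. The balls may be intersected with $\Omega$ if $u=0$ on $\partial\Omega$.
\end{lem}

\begin{proof}
We use rescaled variables centered at $(x_0,T)$, so that $0<\tau\le1$. Take $\varphi\in C_c^\infty(B_2)$ with $0\le\varphi\le1$ and $\varphi=1$ on $B_1$. On the region $\{z\le1\}$ set
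$$\underline v=\tau h(z)+\kappa\varphi^2,\qquad z=\frac{|x|-2}{\sqrt\tau}-M,\qquad h(z)=1+b-(1+b-c_0)z_+^3.$$
Where $z\le0$, the expression $\underline v_t-\Delta\underline v+1+2q|\nabla\underline v|^2/\underline v$ is at most $-b+C\kappa$, which is negative for small $\kappa\le b$. Where $0\le z\le1$, it equals
$$1-h+\Bigl(\frac{z+M}2-\frac{(n-1)\sqrt\tau}{|x|}\Bigr)h'-h''+2q\frac{h'^2}h.$$
This is negative for small $z$, uniformly in $M\ge n$. It is negative for the remaining $z$ if $M$ is large, since $h'\le-c<0$ there. So $G^{-1}(\rho\underline v)$ is a supersolution. It dominates $u$ at $\tau=1$, and on $\{z=1\}$, where $\underline v=c_0\tau$. The comparison principle gives the result with $R=M+4$.
\end{proof}

\subsection{Proof of Proposition~\ref{ode}}

By compactness we may assume $K=\{0\}$. In a fixed ball, \eqref{typeI} gives $|f(u)|\le CF(\tau)$, and then
\begin{equation}\label{grad}
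G^{-1}(\tau)+u+|\nabla u|\le C\sqrt\tau\,F(\tau).
\end{equation}
For the first two terms, integrate $F(\sigma)\le(\tau/\sigma)^{1/2}F(\tau)$ in $\sigma\ge\tau$. For the third, split $u$ into the heat potential of $f(u)$ and a caloric function, and use $\int_\tau^\infty(\sigma-\tau)^{-1/2}(\tau/\sigma)^{3/4}d\sigma=C\sqrt\tau$.

\step1{We have $\cE(v)\le\frac12$ near $(0,T)$.} By \eqref{odelim} and (R), for each $k$ there is $\theta_k\le k^{-4}$ such that $\cE(v)<\frac12$ and $v\le2\tau$ for $|x|\le2k\sqrt{\theta_k}$ and $\theta_k/k\le\tau\le\theta_k$. Consider
$$\mathcal R_k=\bigl\{0<\tau\le\theta_k,\ |x|\le k\sqrt{\theta_k}+k\sqrt\tau\bigr\}.$$
While $\cE(v)\le\frac12$ in $\mathcal R_k$, $v$ decreases in time and so remains defined. If the claim fails, there is therefore a first time $t_k$ at which $\cE(v)(x_k,t_k)=\frac12$ for some $(x_k,t_k)\in\mathcal R_k$. Put $\rho_k=v(x_k,t_k)\le2\theta_k/k$ and
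$$v_k(y,t)=\rho_k^{-1}v(x_k+\sqrt{\rho_k}\,y,T+\rho_kt),\qquad\hat t_k=(t_k-T)/\rho_k.$$
Along a subsequence, $\hat t_k\to\hat t\in[-1/c_0,0]$. Every compact subset of $\{t<\hat t\}$ eventually corresponds to points of $\mathcal R_k$ earlier than $t_k$. By (R) and Lemma~\ref{liou}, $v_k\to1+\hat t-t$ smoothly on such sets.

We now bound $v_k$ on $B_1\times[\hat t-1,\hat t_k]$. A positive lower bound follows from \eqref{typeI} if $\hat t<0$. If $\hat t=0$ it follows from Lemma~\ref{bar}, since $v_k(\cdot,-1)\to2$. For the upper bound, consider
$$u_k=\frac{u-G^{-1}(2\rho_k)}{\rho_kF(\rho_k)}$$
in the same variables, for $|y|\le c\rho_k^{-1/2}$. By \eqref{grad}, $u_k\ge-C\rho_k^{-1/2}$. At time $\hat t-1$ we have $|\nabla u_k|\le C$ and $u_k\to0$ locally uniformly. Also $(\partial_t-\Delta)u_k\ge-C/F(\rho_k)\to0$. For any $\eta>0$ and large $k$, the maximum principle gives
$$u_k\ge-\eta\bigl(1+|y|^2+(2n+1)(t-\hat t+1)\bigr),\qquad \hat t-1\le t\le\hat t_k.$$
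Hence $v_k\le3$ on $B_1\times[\hat t-1,\hat t_k]$. By (R), the functions $\cE(v_k)(0,\cdot)$ are equicontinuous up to $\hat t_k$. So $\cE(v_k)(0,\hat t_k)\to0$, a contradiction.

\step2{Conclusion.} By Step~1, $\sqrt v$ is Lipschitz in $x$ and $-\frac32\le v_t\le-\frac12$. So $v\ge\tau/2$, $v\to0$ as $(x,t)\to(0,T)$, and (R) gives the derivative bounds in a smaller neighborhood. Take any sequence of points in that neighborhood along which $v\to0$, and rescale around them as in the proof of Lemma~\ref{liou}. By that lemma the limit is $1-t$, so $\cE(v)\to0$ along the sequence. This provides $\omega$. \qed

\medskip
In particular $v_T:=\lim_{t\to T}v(\cdot,t)$ is continuous on $U_0$, its zero set is $\Sigma\cap U_0$, and
\begin{equation}\label{vT}
|v(x,t)-v_T(x)-\tau|\le\omega(v(x,t))\,\tau.
\end{equation}

\section{Proof of Theorem~\ref{local}(i) assuming Proposition~\ref{HJ}}

\begin{prop}\label{HJ}
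There are an open set $U\supset K$, constants $s_1,C_1$, a continuous function $\delta(s)\to0$, and a $C^1$ function $\Psi$ on
$$\cG=\{(a,s)\in U\times[s_1,\infty):\ e^sv_T(a)<\tfrac12\}$$
which is $C^\infty$ in $a$, vanishes for $a\in\Sigma$, and satisfies
\begin{align}
|\Psi-v_T|&\le\delta(s)e^{-s},\label{H1}\\
\bigl|\Psi_s+q|\nabla\Psi|^2\bigr|&\le\bigl(C_1|e^s\Psi|^{1/2}+\delta(s)\bigr)|\nabla\Psi|^2+C_1|e^s\Psi|^{1/2}|\Psi|.\label{H2}
\end{align}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{local}(i)]
By \eqref{vT} it suffices to show that $v_T\sim\Phi$.

\step1{Definition of $\psi$.} Fix $\eta_0\in(0,\frac14)$ with $C_1\sqrt{3\eta_0}+\eta_0\le q/2$. Increase $s_1$ so that $\delta\le\eta_0$, and shrink $U$ so that $e^{s_1}v_T<\eta_0$ on $U$. Set
$$\psi=\Psi(\cdot,s_1),\qquad\cG_0=\cG\cap\{e^sv_T<2\eta_0\}.$$
On $\cG_0$, \eqref{H1} and \eqref{H2} give $\Psi_s\le C|\Psi|$. If $a\notin\Sigma$, then $\Psi(a,s)>0$ when $\eta_0<e^sv_T(a)<2\eta_0$, by \eqref{H1}, and hence at all earlier times. So $\Psi\ge0$ on $\cG_0$ and $\{\psi=0\}=\Sigma\cap U$. For $\Lambda>0$ put
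$$\psi_\Lambda(x)=\inf_{y\in U}\Bigl\{\psi(y)+\frac{|x-y|^2}{4\Lambda}\Bigr\}.$$
We have
\begin{equation}\label{mono}
\psi_{\Lambda'}\le\psi_\Lambda\le(\Lambda'/\Lambda)\,\psi_{\Lambda'}\qquad\text{for }\Lambda\le\Lambda'.
\end{equation}

\step2{Estimates along paths.} Fix $\eta\in(0,\eta_0/8)$ with $\eta':=16C_1\sqrt\eta\le\frac12$. Let $x\notin\Sigma$ approach $K$, put $V=v_T(x)$, and define $s$ by $e^sV=\eta$. Then $s\sim|\log V|$, and $\Psi(x,s)\sim V$ by \eqref{H1}. Set
$$q_\pm(\sigma)=q\pm\bigl(2C_1\sqrt\eta+\delta(\sigma)\bigr),\qquad\Lambda_\pm=\int_{s_1}^sq_\pm\,d\sigma,\qquad r(\sigma)=\tfrac12\eta'Ve^{(\sigma-s)/2}.$$
Thus $\int_{s_1}^sr\le\eta'V$. At points $(a,\sigma)\in\cG_0$ with $\sigma\le s$ and $\Psi\le4V$, \eqref{H2} gives
\begin{equation}\label{pm}
-q_+|\nabla\Psi|^2-r\le\Psi_\sigma\le-q_-|\nabla\Psi|^2+r.
\end{equation}
At such points $e^\sigma v_T\le\frac32\eta_0$, by \eqref{H1}. Hence a path in $U$ cannot leave $\cG_0$ while $\Psi\le4V$ along it. Both paths below stay within distance $C\sqrt{sV}=o(1)$ of $x$, hence in $U$.

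Suppose that $H:=\psi(y)+|x-y|^2/(4\Lambda_-)\le2V$ for some $y\in U$. Join $(y,s_1)$ to $(x,s)$ by the path with $\dot X=q_-(x-y)/\Lambda_-$. While $\Psi\le4V$, \eqref{pm} gives
$$\frac d{d\sigma}\Psi(X,\sigma)\le\frac{|\dot X|^2}{4q_-}+r.$$
So $\Psi\le H+\eta'V\le3V$ along the whole path. Evaluating at time $s$, we find
\begin{equation}\label{low}
\psi_{\Lambda_-}(x)\ge(1-\eta'-o(1))V.
\end{equation}
This also holds if there is no such $y$.

Next solve $\dot X=2q_+\nabla\Psi(X,\sigma)$ backward from $X(s)=x$. While $\Psi\le4V$, \eqref{pm} gives $\frac d{d\sigma}\Psi(X,\sigma)\ge|\dot X|^2/(4q_+)-r$. By the Cauchy--Schwarz inequality,
$$\Psi(X(\sigma),\sigma)+\frac{|x-X(\sigma)|^2}{4\Lambda_+}\le\Psi(x,s)+\eta'V\le2V.$$
So the path exists down to $\sigma=s_1$, and
\begin{equation}\label{up}
\psi_{\Lambda_+}(x)\le(1+\eta'+o(1))V.
\end{equation}

\step3{Conclusion.} We have $\Lambda_\pm=(q\pm2C_1\sqrt\eta+o(1))|\log V|$, and $\eta$ is arbitrarily small. Thus \eqref{mono}, \eqref{low} and \eqref{up} give $V\sim\psi_{q|\log V|}(x)$.

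The square root of a nonnegative $C^2$ function is locally Lipschitz. After shrinking $U$, we therefore have $\psi(x)\le2\psi(y)+C|x-y|^2$, whence $\psi_\Lambda\le\psi\le C\Lambda\psi_\Lambda$ for $\Lambda\ge1$. It follows that $|\log V|\sim|\log\psi(x)|$, and \eqref{mono} yields $V\sim\Phi(x)$.
\end{proof}

\section{Proof of Proposition~\ref{HJ}}

\subsection{Preliminaries}

Choose an open set $U\supset K$, $r_0>0$ and $\chi\in C_c^\infty(U_0)$ with $\chi=1$ within distance $2r_0$ of $U$. For $a\in U$ define
$$w(a,y,s)=e^s\chi(x)\bigl(v(x,t)-\tau\bigr),\qquad Y(a,y,s)=-\chi(x)v_t(x,t),$$
where $x=a+e^{-s/2}y$ and $\tau=e^{-s}$. On functions of $(a,y,s)$, $\nabla$ means $\nabla_y$. By \eqref{flat}, $\nabla^2w$, $Y$ and $\nabla Y$ are bounded. For $|y|\le r_0e^{s/2}$ we have $w\ge-\frac12$ and
$$w_s=\cL w-Q\bigl(e^{-s}(1+w)\bigr)\frac{|\nabla w|^2}{1+w},\qquad\cL=\Delta-\tfrac12y\cdot\nabla+1.$$
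Distinguishing the cases $v\le\sqrt\tau$ and $v\ge\sqrt\tau$, we also find in this region
$$\frac{|\nabla w|}{1+w}\le\Bigl(\frac{\omega(v)\tau}v\Bigr)^{1/2}\le2\eps_1(s),\qquad\eps_1(s):=\omega(e^{-s/2})^{1/2}+e^{-s/4}.$$
Put $\eps(s)=s^{-1}\int_0^s\sqrt{\eps_1}$. This function is continuous and decreases to $0$, and $s\eps(s)$ increases. Hence
\begin{equation}\label{eps}
\eps_1=o(\eps),\qquad\eps(s)\ge c/s,\qquad\eps(r)\le(1+s-r)\eps(s)\quad(1\le r\le s).
\end{equation}

\noindent{\it Truncation.} Extend $Q$ from the range of $v$ to $(0,\infty)$, keeping all $(v\partial_v)^kQ$ bounded. Let $J\ge\frac14$ be smooth, with $J(w)=1+w$ for $w\ge-\frac12$ and $J$ constant for $w\le-1$. Let $\Gamma\in C_c^\infty(\R^n)$ equal $|\mathsf p|^2$ for $|\mathsf p|\le1$. Set
$$N(s,w,\mathsf p)=\eps^2\,Q(e^{-s}J)\,J\,\Gamma\Bigl(\frac{\mathsf p}{\eps J}\Bigr),\qquad J=J(w),\quad\eps=\eps(s).$$
Then $N(s,w,0)=0$ and
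\begin{equation}\label{N}
|\partial_w^i\partial_{\mathsf p}^jN|\le C_{i,j}\,\eps^{2-j}\qquad(i+j\ge1).
\end{equation}
We abbreviate $N(w)=N(s,w,\nabla w)$ and write $N'(w)=N_{\mathsf p}\cdot\nabla+N_w$. We call an operator $A=b\cdot\nabla+c$ with continuous coefficients \emph{small} if $|b|+|c|\le C_0\eps$, where $C_0$ is fixed so that all $N'(w)$ are small.

For $s\ge s_0$ large, the truncation is inactive on $w$ when $|y|\le r_0e^{s/2}$. From \eqref{veq} and its time derivative we get, on all of $\R^n$,
\begin{equation}\label{weq}
w_s=\cL w-N(w)+E,\qquad(e^sY)_s=\bigl(\cL-N'(w)\bigr)(e^sY)+E'.
\end{equation}
The errors $E,E'$ are functions of $(x,s)$ and vanish for $|y|\le r_0e^{s/2}$. By \eqref{flat}, each of their $x$-derivatives is $O(e^{Cs})$ for some $C$.

\smallskip
\noindent{\it Function spaces.} For $0<\lambda\le\frac14$ put
$$|h|_\lambda=\sup_ye^{-\lambda|y|}|h(y)|,\qquad\|h\|_\lambda=|h|_\lambda+|\nabla h|_\lambda.$$
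A continuous function $z(a,y,s)$ is \emph{tempered} if $\sup_{a,s}e^{-\lambda s}|z|_\lambda<\infty$ for every $\lambda$. Let $\cT^j$ be the algebra of functions whose $a$-derivatives of order at most $j$ exist and are tempered. By their support property, $e^{ks}E$ and $e^{ks}E'$ lie in $\cT^\infty$ for every $k$.

Let $d\gamma=(4\pi)^{-n/2}e^{-|y|^2/4}dy$ and $\gamma(h)=\int h\,d\gamma$. The operator $\cL$ is self-adjoint in $L^2(\gamma)$, with eigenvalue $1-j/2$ on the Hermite polynomials of degree $j$. Let $\Pi_k$ be the orthogonal projection onto the space $\mathcal P_k$ of polynomials of degree less than $k$. Subtracting a Taylor polynomial and integrating along rays, we get
\begin{equation}\label{poin}
\|(1-\Pi_k)h\|_\lambda\le C_{k,\lambda}|\nabla^kh|_\lambda\qquad(k\ge1).
\end{equation}
The semigroup $S(s)=e^{s\cL}$ is given by Mehler's formula
$$S(s)h(y)=e^s\int h\bigl(e^{-s/2}y+\sqrt{1-e^{-s}}\,y'\bigr)\,d\gamma(y').$$
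It shows that $|\nabla^kS(s)h|_\lambda\le Ce^{\mu s}|h|_\lambda$ for $s\ge1$, where $\mu=1-k/2$. With \eqref{poin} and the usual smoothing for $s\le1$, we obtain for $s>0$
\begin{equation}\label{sg}
\|S(s)(1-\Pi_k)h\|_\lambda\le C_\lambda(1+s^{-1/2})e^{\mu s}|h|_\lambda,\qquad
\|S(-s)\Pi_kh\|_\lambda\le C_\lambda e^{-(\mu+1/2)s}|h|_\lambda.
\end{equation}
The term $s^{-1/2}$ can be dropped if $|h|_\lambda$ is replaced by $\|h\|_\lambda$.

\begin{lem}\label{lin}
The following holds if $s_0$ is large. Let $k\in\{1,2\}$, $\mu=1-k/2$, $\sigma\ge s_0$, and let $A=b\cdot\nabla+c$ be small. Put $[g]_\lambda=\sup_{s\ge\sigma}e^{-(\mu+\lambda)(s-\sigma)}|g(s)|_\lambda$. If $\|h\|_{1/4}+[g]_{1/4}<\infty$, the problem
\begin{equation}\label{lp}
z_s=(\cL-A)z+g\quad(s>\sigma),\qquad z(\sigma)-h\in\mathcal P_k
\end{equation}
has a unique mild solution with $[z]_{1/4}+[\nabla z]_{1/4}<\infty$. For $0<\lambda\le\frac14$,
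\begin{equation}\label{lpest}
[z]_\lambda+[\nabla z]_\lambda\le C_\lambda\bigl(\|h\|_\lambda+[g]_\lambda\bigr),
\end{equation}
with $C_\lambda$ independent of $\sigma$ and $A$. If $b,c,h,\nabla h,e^{-\mu s}g\in\cT^j$, then $e^{-\mu s}z,\,e^{-\mu s}\nabla z\in\cT^j$.
\end{lem}

\begin{proof}
Under the growth condition, \eqref{lp} is equivalent to
\begin{equation}\label{fix}
z=S(s-\sigma)(1-\Pi_k)h+\mathcal K(g-Az),
\end{equation}
where
$$\mathcal Kg(s)=\int_\sigma^sS(s-r)(1-\Pi_k)g(r)\,dr-\int_s^\infty S(s-r)\Pi_kg(r)\,dr.$$
By \eqref{sg}, $[\mathcal Kg]_\lambda+[\nabla\mathcal Kg]_\lambda\le C_\lambda[g]_\lambda$. Since $\eps\to0$, the right side of \eqref{fix} is a contraction for the $\lambda$-norm when $\sigma$ exceeds some $s_\lambda$. We take $s_0\ge s_{1/4}$. The spaces are nested, so the fixed points agree, and \eqref{lpest} follows for $\sigma\ge s_\lambda$. If $\sigma<s_\lambda$, the case $\lambda=\frac14$ bounds the polynomial $z(\sigma)-h$. Gronwall's lemma then bounds $\|z\|_\lambda$ on $[\sigma,s_\lambda]$, and we restart from $s_\lambda$.

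Tempered functions depend continuously on $a$ in each weighted norm, because they are bounded in the stronger ones. The difference $z(a')-z(a)$ solves \eqref{lp} for the operator $A(a)$, with datum $h(a')-h(a)$ and source $g(a')-g(a)-(A(a')-A(a))z(a')$. So \eqref{lpest} gives the case $j=0$. For $j\ge1$ it shows that difference quotients converge to the solution with datum $\partial_ah$ and source $\partial_ag-(\partial_aA)z$. We conclude by induction.
\end{proof}

\subsection{Proof of Proposition~\ref{HJ}}

We write $\|\cdot\|=\|\cdot\|_{1/12}$, so that products of three factors can be estimated in $|\cdot|_{1/4}$.

\step1{The corrected solution.} Take $k=2$ and $\sigma=s_0$. The same contraction argument gives a unique $w^*$, with finite $\frac14$-norm, such that
$$w^*_s=\cL w^*-N(w^*)+E,\qquad w^*(s_0)-w(s_0)\in\mathcal P_2.$$
By standard parabolic regularity, its $y$-derivatives of positive order are bounded on bounded time intervals. Since $N(w^*)$ is a small operator applied to $w^*$, \eqref{lpest} bounds $w^*$ and $\nabla w^*$ in every $\lambda$-norm. From now on let
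$$A=N'(w^*)=b\cdot\nabla+c.$$

We claim that $w^*,\nabla w^*\in\cT^\infty$. The difference $w^*(a')-w^*(a)$ solves \eqref{lp} with an averaged small operator, so it is $O(|a'-a|)$ in every $\lambda$-norm. The second derivatives of $N$ are bounded. Hence the difference quotients converge to the solution of \eqref{lp} with operator $A$, datum $\partial_aw(s_0)$ and source $\partial_aE$. If $w^*,\nabla w^*\in\cT^j$, then $b,c\in\cT^j$ by \eqref{N} and $\eps\ge c/s$. Lemma~\ref{lin} then gives $w^*,\nabla w^*\in\cT^{j+1}$, and the claim follows.

Put $D=w-w^*$ and $\alpha(a,s)=\|\Pi_2D\|_{L^2(\gamma)}$. If $a\in\Sigma$, then \eqref{flat} and \eqref{vT} give $|w|+|\nabla w|\le C(1+|y|^2)$, so $D=0$ by uniqueness.

\step2{The difference is almost affine.} We show that, if $s_0$ is large,
\begin{equation}\label{cone}
\alpha_s\ge\alpha/4,\qquad\|(1-\Pi_2)D\|\le C\eps\alpha.
\end{equation}
We have $D_s=(\cL-\tilde A)D$ with $\tilde A$ small, and $D(s_0)$ is affine; we may assume it is nonzero. As long as $\|(1-\Pi_2)D\|\le\alpha$, we have $\|D\|\le C\alpha$, hence $\alpha_s\ge(\frac12-C\eps)\alpha\ge\alpha/4$. By \eqref{sg} and \eqref{eps},
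$$\|(1-\Pi_2)D(s)\|\le C\alpha(s)\int_{s_0}^s\bigl(1+(s-r)^{-1/2}\bigr)\eps(r)e^{-(s-r)/4}dr\le C\eps(s)\alpha(s).$$
These constants do not depend on $s_0$, so a continuity argument gives \eqref{cone}. We now fix $s_0$.

\step3{Estimates where $\alpha\le1$.} In the rest of the proof, $o(\cdot)$ refers to $s\to\infty$, uniformly on $\{\alpha\le1\}$. Apply \eqref{lpest} to $w^*$ with $\sigma=s$ and $h=(1-\Pi_2)w^*(s)$. Using \eqref{poin} and \eqref{cone}, we get
\begin{equation}\label{ws}
\|w^*(s)\|\le C\bigl(|\nabla^2w(s)|_{1/12}+\eps\alpha+e^{-s}\bigr).
\end{equation}
In particular $\|w(s)\|\le C$ when $\alpha\le1$. For $|y|\le s$ and large $s$ this gives $v=e^{-s}(1+w)\le e^{-s/2}$, hence $\cE(v)\le\eps_1^2$. For $|y|\ge s$ the weight is at most $e^{-s/12}=o(\eps)$. Therefore
\begin{equation}\label{sm1}
|\nabla^2w|_{1/12}+|\nabla w(a,0,s)|+\|Y-1\|=o(\eps).
\end{equation}
It follows from \eqref{ws} and \eqref{sm1} that
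\begin{equation}\label{sm2}
\|w-w(a,0,s)\|=o(\eps),\qquad\|w^*\|\le(C\alpha+o(1))\eps.
\end{equation}
By \eqref{vT}, $w(a,0,s)=e^sv_T(a)+o(1)$. Consequently
\begin{equation}\label{sm3}
\|D-e^sv_T(a)\|=o(1),\qquad\alpha=e^sv_T(a)+o(1).
\end{equation}
Take $s_1$ large and shrink $U$ so that $\alpha(\cdot,s_1)<1$. By \eqref{sm3} and continuity in $s$, $\alpha<1$ throughout $\cG$.

\step4{The most unstable component.} Given $a$, $\sigma\ge s_0$ and $h$, let $z$ solve \eqref{lp} with $k=1$, $g=0$ and $A=N'(w^*)$. Define the number $\pi_\sigma h=h-z(\sigma)$. The functional $\pi_\sigma$ is linear and $\pi_\sigma1=1$. Its kernel consists of the data at time $\sigma$ of those solutions of $z_s=(\cL-A)z$ which satisfy $\|z\|_{1/4}=O(e^{3s/4})$. We need four properties.

First,
\begin{equation}\label{p1}
|\pi_\sigma h-\gamma(h)|\le C\eps(\sigma)|h|_{1/4}.
\end{equation}
Indeed, \eqref{fix} is also a contraction for the time weight $(1+(s-\sigma)^{-1/2})e^{3(s-\sigma)/4}$, so $\|z(s)\|_{1/4}$ is at most $C|h|_{1/4}$ times this weight. Moreover \eqref{fix} gives $\gamma(h)-\pi_\sigma h=\int_\sigma^\infty e^{\sigma-r}\gamma(Az)\,dr$.

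Second, $\pi_\sigma$ is smooth in $a$ by Lemma~\ref{lin}, and
\begin{equation}\label{p2}
|(\nabla_a\pi_\sigma)h|\le Ce^{\sigma/8}\|h\|.
\end{equation}
This follows from \eqref{lpest}, since $\partial_az$ solves \eqref{lp} with datum $0$ and source $-(\partial_aA)z$, and $\partial_aA$ has tempered coefficients.

Third, every solution of $z_s=(\cL-A)z+g$ satisfies
\begin{equation}\label{p3}
\frac d{ds}\pi_sz=(1-\pi_sc)\,\pi_sz+\pi_sg.
\end{equation}
To see this, let $\mathcal U(s,\sigma)$ be the propagator of $\cL-A$. The functionals $\pi_s\mathcal U(s,\sigma)$ and $\pi_\sigma$ have the same kernel. So $\pi_s\mathcal U(s,\sigma)/M(s)=\pi_\sigma/M(\sigma)$, where $M(s)=\pi_s\mathcal U(s,s_0)1\ne0$. Duhamel's formula gives $(\pi_sz/M)_s=\pi_sg/M$. The choice $z=1$, $g=c-1$ shows that $M'/M=1-\pi_sc$, and \eqref{p3} follows.

Fourth,
\begin{equation}\label{p4}
\pi_s(\nabla_aD)=e^{s/2}\pi_s(\nabla D).
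\end{equation}
Indeed, $\nabla_aw=e^{s/2}\nabla w$ and $\nabla_aE=e^{s/2}\nabla E$. By the second identity, each component of $\nabla_aw^*-e^{s/2}\nabla w^*$ solves $z_s=(\cL-A)z$. By Step~1 it satisfies $|z|_{1/4}=O(e^{3s/4})$, and smoothing over unit time intervals gives the same bound for $\nabla z$. So it lies in the kernel of $\pi_s$.

\step5{Definition of $\Psi$.} Let $\hat Y\in\cT^\infty$ solve \eqref{lp} with $k=2$, $\sigma=s_0$, $h=0$ and $g=E'$. Put
$$\xi=\pi_sD,\qquad\zeta=\pi_s(\nabla D),\qquad\nu=\pi_s\bigl(Y-e^{-s}\hat Y\bigr),\qquad\Psi=e^{-s}\xi/\nu.$$
By \eqref{sm1}, \eqref{p1}, \eqref{p2} and $\nabla_aY=e^{s/2}\nabla Y$,
\begin{equation}\label{nu}
\nu=1+o(1),\qquad\nabla_a\nu=o(e^{s/2}).
\end{equation}
So $\Psi$ is well defined on $\cG$ if $s_1$ is large, and it vanishes for $a\in\Sigma$. By Lemma~\ref{lin} it is $C^\infty$ in $a$, with bounds locally uniform in $s$. Together with \eqref{p3}, this shows that it is $C^1$ in $(a,s)$. By \eqref{sm3}, $\xi=e^sv_T+o(1)$, which proves \eqref{H1}.

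Since $\Pi_2D=\gamma(D)+\gamma(\nabla D)\cdot y$, estimates \eqref{cone} and \eqref{p1} give
\begin{equation}\label{xz}
C^{-1}\alpha\le|\xi|+|\zeta|\le C\alpha,\qquad|\nabla D-\zeta|_{1/12}\le C\eps\alpha.
\end{equation}
By \eqref{p2} and \eqref{p4}, $\nabla_a\xi=e^{s/2}\zeta+O(e^{s/8}\alpha)$. With \eqref{nu} we obtain
\begin{equation}\label{gradPsi}
Z:=e^{s/2}\nabla_a\Psi=\zeta+o(\alpha),\qquad\alpha\le C(|\xi|+|Z|).
\end{equation}

\step6{The Hamilton--Jacobi inequality.} We have $D_s=(\cL-A)D-R$, where
$$R=N(w)-N(w^*)-N'(w^*)D=\int_0^1(1-\theta)\,N''(w^*+\theta D)[D,D]\,d\theta.$$
Here $N''(0)[D,D]=2Q(e^{-s})|\nabla D|^2$. By \eqref{N}, the coefficients of $N''(z)-N''(0)$ are bounded by $C(|z|+|\nabla z|/\eps)$. For $z=w^*+\theta D=(1-\theta)w^*+\theta w$, this is at most $(C\alpha+o(1))e^{|y|/12}$, by \eqref{cone} and \eqref{sm2}. Using \eqref{p1}, \eqref{xz} and \eqref{gradPsi}, we deduce that
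$$\bigl|\pi_sR-q|Z|^2\bigr|\le(C\alpha+o(1))\alpha^2.$$
By \eqref{weq}, $e^sY-\hat Y$ solves $z_s=(\cL-A)z+g$ with $g=e^s(N'(w^*)-N'(w))Y$, and $|g|_{1/4}\le Ce^s\alpha$. So \eqref{p3} gives
$$\xi_s=(1-\pi_sc)\xi-\pi_sR,\qquad\nu_s=-(\pi_sc)\nu+O(\alpha).$$
The terms $\pi_sc$ cancel in the quotient, and $e^s\Psi_s=-\pi_sR/\nu+O(\alpha|\xi|)$. Now $\xi$ is bounded and $\alpha=|\xi|+o(1)$. Using \eqref{gradPsi} and $|\xi||Z|\le|\xi|^{1/2}|Z|^2+|\xi|^{3/2}$, we conclude that
$$\bigl|e^s\Psi_s+q|Z|^2\bigr|\le(C\alpha+o(1))\alpha^2+C\alpha|\xi|\le\bigl(C|\xi|^{1/2}+o(1)\bigr)|Z|^2+C|\xi|^{3/2}.$$
Since $\xi=\nu e^s\Psi$, this is \eqref{H2}. \qed

\section{Proof of Theorem~\ref{local}(ii), Theorem~\ref{main} and Corollary~\ref{cor}}

\subsection{Proof of Theorem~\ref{local}(ii)}

Let $\psi$ vanish to infinite order at $a\in K$. Unless indicated, functions are evaluated at this fixed $a$.

\step1{Superexponential decay.} By \eqref{gradPsi}, $\alpha(a',s_1)=O(|a'-a|^j)$ for all $j$. By \eqref{cone} and the linear equation for $D$, the same holds for $\|D(a',s)\|$ at each fixed $s$. So all $a$-derivatives of $D$ vanish at $a$, and
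\begin{equation}\label{temp}
e^{js/2}\nabla^jw=\nabla_a^jw=\nabla_a^jw^*\quad\text{is tempered for every }j\ge0.
\end{equation}
Suppose that $e^{\beta s}\nabla w$ is tempered, with $2\beta$ a positive integer; this holds for $\beta=\frac12$. Since $|N(w)|\le C|\nabla w|^2$, the coefficients $w_j=\gamma(\nabla^jw)$ satisfy, for all $\lambda>0$,
$$w_j'=(1-j/2)w_j+O(e^{(\lambda-2\beta)s}),\qquad w_j=O(e^{(\lambda-j/2)s}).$$
For $j<4\beta$ we integrate $(e^{(j/2-1)s}w_j)'$ from infinity and get $w_j=O(e^{(\lambda-2\beta)s})$. These coefficients determine $\Pi_{4\beta}w$. By \eqref{poin} and \eqref{temp} with $j=4\beta$, both $e^{2\beta s}w$ and $e^{2\beta s}\nabla w$ are tempered. By iteration, $\|w(s)\|_{L^2(\gamma)}$ decays faster than every exponential.

\step2{Unique continuation.} In similarity variables, $z=\chi\,(u-G^{-1}(\tau))/(\tau F(\tau))$ satisfies $|z|\le C|w|$ and
$$z_s=\cL z+Wz+E'',\qquad W=Q(\tilde v)\tau/\tilde v-Q(\tau),\qquad\|E''\|_{L^2(\gamma)}\le C\exp(-ce^s),$$
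where $\tilde v$ lies between $\tau$ and $v$. The potential $W$ is bounded. Since $v_T\le2\psi$ near $a$, we have $v/\tau\to1$, and hence $W\to0$, uniformly for $|y|\le e^{s/4}$.

Let $\|\cdot\|_*$ be the norm of $L^2(d\gamma\,ds)$. We use two standard Carleman inequalities (cf.~\cite{E}). If $\varphi$ vanishes for small $s$, $\beta\in\frac14+\mathbb N$ and $M>0$, then
\begin{equation}\label{carl}
\|e^{\beta s}\varphi\|_*\le4\|e^{\beta s}(\partial_s-\cL)\varphi\|_*,\qquad
\sqrt{2M}\,\|e^{\beta s+Ms^2}\varphi\|_*\le\|e^{\beta s+Ms^2}(\partial_s-\cL)\varphi\|_*,
\end{equation}
provided the left sides are finite. Both are proved mode by mode. The first follows by Fourier transform in $s$, since $-\beta$ is at distance $\frac14$ from the spectrum of $\cL$. The second follows from $\int(g'-bg)^2\ge\int b'g^2$.

Apply them to $\varphi=\theta z$, where $\theta(s)$ vanishes for $s\le s_2$ and equals $1$ for $s\ge s_2+1$, with $s_2$ large. In the first inequality, the part of $Wz$ in $\{|y|\le e^{s/4}\}$ is absorbed by the left side. The other terms have $L^2(\gamma)$ norm at most $C\exp(-ce^{s/2})$. Hence $\|e^{\beta s}\varphi\|_*\le(C\beta)^{2\beta}$. Optimizing in $\beta$ gives
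$$I(s):=\int_s^{s+1}\|z\|^2_{L^2(\gamma)}\le C\exp(-ce^{s/2}).$$
The second inequality now applies, and for large $M$ it absorbs all of $Wz$. It gives $\|e^{\beta s}\varphi\|_*\le(C\beta)^\beta$, hence $I(s)\le C\exp(-ce^s)$.

Suppose that some point of $B_r(a)$ is not in $\Sigma$. Then $v\ge2\tau$, and so $|z|\ge c$, on a fixed ball contained in $B_r(a)$ for $t$ near $T$. This implies $I(s)\ge c\exp(-r^2e^s)$, which is impossible for small $r$. \qed

\subsection{Proof of Theorem~\ref{main}}

By Lemma~\ref{class}, \eqref{f2} holds and $G^{-1}$ varies regularly at $0$ with index $-1/(p-1)$. So Theorem~\ref{known}(i) gives \eqref{typeI} in all of $\Omega$. Let $a\in\Sigma$ and consider
$$u_\rho(y,t)=u(a+\sqrt\rho\,y,T+\rho t)/G^{-1}(\rho),\qquad\rho\to0.$$
By parabolic estimates, subsequences converge locally uniformly to ancient solutions of $z_t-\Delta z=z^p/(p-1)$ with $0\le z\le C|t|^{-1/(p-1)}$. If $a\in\Omega$, Theorem~\ref{known}(ii) gives $z=(b-t)^{-1/(p-1)}$ for some $b\in[0,\infty]$. If $a\in\partial\Omega$, then $z$ solves the Dirichlet problem in a half-space. The same theorem, applied to its odd extension, gives $z=0$, that is, $b=\infty$.

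If $b>0$, Lemma~\ref{bar} contradicts $a\in\Sigma$. So $a\in\Omega$ and \eqref{odelim} holds. Theorem~\ref{local}(i) and the regular variation of $G^{-1}$ give \eqref{profile}.

Suppose that $\psi$ vanishes to infinite order at some $a\in K$. By Theorem~\ref{local}(ii), the interior of $\Sigma$ is nonempty. It is also closed in $\R^n$: at a point of its closure, the corresponding function $\psi$ vanishes to infinite order, so Theorem~\ref{local}(ii) applies again. Hence $\Sigma=\Omega=\R^n$.

Now define $z$ as in Step~2 above, but without the cutoff $\chi$. By \eqref{typeI}, $z$ and its potential are bounded. Thus $I(s)\le C\exp(-ce^s)$ still holds, and now $E''=0$. The second inequality in \eqref{carl} gives $\|e^{\beta s}\theta z\|_*\le Ce^{\beta(s_2+1)}$. Letting $\beta\to\infty$, we find $z=0$ for $s>s_2+1$. So $u$ is homogeneous. \qed

\subsection{Proof of Corollary~\ref{cor}}

Write $\Lambda=q|\log\psi(x)|$.

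\smallskip
(i) Choose coordinates with $\ker\nabla^2\psi(0)=\{x'=0\}$. By the implicit function theorem, $\{\nabla_{x'}\psi=0\}$ is a smooth graph $\{x'=h(x'')\}$ with $h=O(|x''|^2)$. It contains $\Sigma$, because $\psi\ge0$.

For the measure bound we argue as in \cite{B}. Choose a basis $(e_i)$ with $P(e_i)\ne0$. By Rolle's theorem, each line parallel to some $e_i$ meets $\Sigma$ at most $m$ times in a small ball. In that ball, $\Sigma$ is covered by the hypersurfaces $\{\partial^\beta\psi=0,\ \nabla\partial^\beta\psi\ne0\}$ with $|\beta|<m$. The area formula for the $n$ projections along the $e_i$ gives the bound.

\smallskip
(ii) The linear forms $\partial^\beta P$ with $|\beta|=m-1$ span the dual of $\R^k$, since otherwise $P$ would vanish on a line of $\R^k$. Select $k$ independent ones. The corresponding equations $\partial^\beta\psi=0$ define a smooth graph $\{x'=h(x'')\}$ containing all zeros of order $m$. By invariance of domain, these zeros fill the graph near $0$. Taylor's formula in $x'$ gives $\psi\sim P(x'-h(x''))$. So the graph equals $\Sigma$, $\psi$ is comparable with $d^m$, and $\Lambda\sim mq|\log d|$.

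If $m=2$, then $d^2/(C+4\Lambda)\le\Phi\le d^2/(4\Lambda)$. If $m\ge4$, only points with $|x-y|^2\le4\Lambda\psi(x)=o(d^2)$ matter in \eqref{Phi}, and these satisfy $\psi(y)\sim\psi(x)$. Both formulas follow.

\smallskip
(iii) Since $\psi\ge\Phi\sim G(u(\cdot,T))$, we have $\psi\ge|x|^{N'}$ for some integer $N'$. Hence $\Lambda\le C|\log|x||$. Take $h$ from (i) and put $g(x'')=\psi(h(x''),x'')$ and $r(x)=|x'-h(x'')|$. Then $\psi-g$ is comparable with $r^2$.

Since $g\ge0$ and $\nabla^2g(0)=0$, we have $g=O(|x''|^4)$ and $\nabla^2g=O(|x''|^2)$. Evaluating $g\ge0$ at $x''-\nabla g/(M|x''|^2)$, with $M$ large, gives $|\nabla\sqrt g|\le C|x''|$.

Let $H=g(x'')+r(x)^2/(4\Lambda)$. The choice $y=(h(x''),x'')$ shows that $\Phi\le H$. Conversely, let $y$ satisfy $\psi(y)+|x-y|^2/(4\Lambda)\le H$. Then $|x-y|^2\le4\Lambda H\le C|x|^2$ and $r(y)\le C\sqrt H$, so
$$\sqrt{g(x'')}\le\sqrt{g(y'')}+C|x|\sqrt{\Lambda H},\qquad r(x)\le(1+o(1))|x-y|+C\sqrt H.$$
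Since $|x|^2\Lambda\to0$ and $\Lambda\to\infty$, we get $H\le\psi(y)+|x-y|^2/(4\Lambda)+o(H)$. Thus $\Phi\sim H$, which is \eqref{ft} with smooth $g$ and $h$. Finally $g\ge|x''|^{N'}$. Replacing $g$ and $h$ by their Taylor polynomials of degree $N'$ therefore changes $g$ by $o(g)$ and $r$ by $o(\sqrt g)$, and \eqref{ft} is preserved. \qed

\section{Appendix: Known facts and auxiliary results}

Part (i) below is due to Souplet \cite[Theorem~3.1]{S}, in the form recalled in \cite[Theorem~7.1(i)]{CS}. Part (ii) is the Liouville theorem of Merle and Zaag \cite{MZ98,MZ00}. They are used only to deduce Theorem~\ref{main} from Theorem~\ref{local}.

\begin{thm}\label{known}
Let $1<p<p_S$.

(i) Under \eqref{f0}--\eqref{f1}, every solution of \eqref{eq} with $T<\infty$ satisfies $\|u(t)\|_\infty\le CG^{-1}(T-t)$ for $t$ near $T$.

(ii) Every real solution of $z_t-\Delta z=|z|^{p-1}z$ in $\R^n\times(-\infty,0)$ with $|z|\le C|t|^{-1/(p-1)}$ is independent of $x$.
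\end{thm}

\begin{lem}\label{class}
Assume \eqref{f0}.

(i) If \eqref{f1} holds with $p>1$, then $fG/u\to1/(p-1)$ and \eqref{f2} holds with $q=p/(p-1)$.

(ii) Suppose that $G$ is finite and $f'\to\infty$. Put $\kappa=ff''/f'^2$ and $\mathcal D=(f/f')\,\partial_u$. If $\kappa\to1$ and all $\mathcal D^k\kappa$ are bounded near $\infty$, then \eqref{f2} holds with $q=1$.
\end{lem}

\begin{proof}
As a function of $u$, $Q=f'G$ and $v\partial_v=-fG\,\partial_u$.

(i) Put $\varrho=uf'/f$ and $\theta=fG/u$. Then $\varrho\to p$, all $(u\partial_u)^k\varrho$ are bounded, and $\theta\to1/(p-1)$ by l'H\^opital's rule. The claim follows by induction from $Q=\varrho\theta$, $u\theta'=\varrho\theta-\theta-1$ and $v\partial_v=-\theta\,u\partial_u$.

(ii) L'H\^opital's rule gives $Q\to1$. The bounds follow by induction from $\mathcal DQ=\kappa Q-1$ and $v\partial_v=-Q\,\mathcal D$.
\end{proof}

\begin{thebibliography}{99}\small

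\bibitem{B} C. B\"ar, Zero sets of solutions to semilinear elliptic systems of first order, Invent. Math. 138 (1999).

\bibitem{Ch} L. D. Chabi, Asymptotic blow-up behavior for the semilinear heat equation with non scale invariant nonlinearity, arXiv:2409.12660.

\bibitem{Cexp} L. D. Chabi, Refined blow-up behavior for reaction-diffusion equations with non scale invariant exponential nonlinearities, arXiv:2502.06426.

\bibitem{Cfast} L. D. Chabi, Refined blow-up behavior for semilinear heat equations with arbitrarily fast growing nonlinearities, arXiv:2610.20013.

\bibitem{CS} L. D. Chabi, Ph. Souplet, Refined behavior and structural universality of the blow-up profile for the semilinear heat equation with non scale invariant nonlinearity, arXiv:2404.11863.

\bibitem{E} L. Escauriaza, Carleman inequalities and the heat operator, Duke Math. J. 104 (2000).

\bibitem{FK} S. Filippas, R. V. Kohn, Refined asymptotics for the blowup of $u_t-\Delta u=u^p$, Comm. Pure Appl. Math. 45 (1992).

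\bibitem{FL} S. Filippas, W. Liu, On the blowup of multidimensional semilinear heat equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 10 (1993).

\bibitem{FII} Y. Fujishima, R. Ichiya, N. Ioku, Nondegeneracy and asymptotic behavior of type I blow-up for semilinear heat equations with general nonlinearities, arXiv:2610.19332.

\bibitem{FI} Y. Fujishima, N. Ioku, Existence and nonexistence of solutions for the heat equation with a superlinear source term, J. Math. Pures Appl. 118 (2018).

\bibitem{GV} V. A. Galaktionov, J. L. V\'azquez, Blow-up for quasilinear heat equations described by means of nonlinear Hamilton--Jacobi equations, J. Differential Equations 127 (1996).

\bibitem{GNZ} T.-E. Ghoul, V. T. Nguyen, H. Zaag, Refined regularity of the blow-up set linked to refined asymptotic behavior for the semilinear heat equation, arXiv:1610.05722.

\bibitem{GK} Y. Giga, R. V. Kohn, Nondegeneracy of blowup for semilinear heat equations, Comm. Pure Appl. Math. 42 (1989).

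\bibitem{HV} M. A. Herrero, J. J. L. Vel\'azquez, Blow-up profiles in one-dimensional, semilinear parabolic problems, Comm. Partial Differential Equations 17 (1992).

\bibitem{HTZ} K. Hisa, J. Takahashi, E. Zhanpeisov, A note on boundary blow-up for the subcritical semilinear heat equation, arXiv:2612.26875.

\bibitem{MZ98} F. Merle, H. Zaag, Optimal estimates for blowup rate and behavior for nonlinear heat equations, Comm. Pure Appl. Math. 51 (1998).

\bibitem{MZ00} F. Merle, H. Zaag, A Liouville theorem for vector-valued nonlinear heat equations and applications, Math. Ann. 316 (2000).

\bibitem{MZr} F. Merle, H. Zaag, Behavior rigidity near non-isolated blow-up points for the semilinear heat equation, arXiv:2103.12795.

\bibitem{MZd} F. Merle, H. Zaag, On degenerate blow-up profiles for the subcritical semilinear heat equation, arXiv:2205.06795.

\bibitem{S} Ph. Souplet, Universal estimates and Liouville theorems for superlinear problems without scale invariance, Discrete Contin. Dyn. Syst. 43 (2023).

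\bibitem{VG} A. Vanderbauwhede, S. A. van Gils, Center manifolds and contractions on a scale of Banach spaces, J. Funct. Anal. 72 (1987).

\bibitem{V92} J. J. L. Vel\'azquez, Higher dimensional blow up for semilinear parabolic equations, Comm. Partial Differential Equations 17 (1992).

\bibitem{V93} J. J. L. Vel\'azquez, Classification of singularities for blowing up solutions in higher dimensions, Trans. Amer. Math. Soc. 338 (1993).

\bibitem{Vm} J. J. L. Vel\'azquez, Estimates on the $(n-1)$-dimensional Hausdorff measure of the blow-up set for a semilinear heat equation, Indiana Univ. Math. J. 42 (1993).

\bibitem{W} B. White, The nature of singularities in mean curvature flow of mean-convex sets, J. Amer. Math. Soc. 16 (2003).

\bibitem{Z02} H. Zaag, On the regularity of the blow-up set for semilinear heat equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 19 (2002).

\bibitem{Z06} H. Zaag, Determination of the curvature of the blow-up set and refined singular behavior for a semilinear heat equation, Duke Math. J. 133 (2006).

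\end{thebibliography}

\end{document}
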